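\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[The Prescribed Jacobian Equation with $L^p$ Data]
{Sobolev Solutions to the Prescribed Jacobian Equation with $L^p$ Data: the Sharp Thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^d$, $d\geq2$, be a bounded $C^{1,1}$ domain and let $f\in L^p(\Omega)$, $1<p\leq\infty$, be positive with mean one. Assume that some negative power of $f$ is integrable, for instance that $\inf f>0$. For every $q<p$ we construct a homeomorphism $\phi\in W^{1,q}$ which fixes the boundary and solves the equation $\det\nabla\phi=f$. If $f$ is bounded near the boundary, every $q<dp$ is possible. Neither threshold can be raised. The main tool is an iterated random horizontal shaking of the density, after which the equation can be solved, up to a small relative error, by integration in the vertical direction.
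\end{abstract}
\maketitle

\section{Introduction}
Given a bounded domain $\Omega\subset\R^d$ and a positive function $f$ with $\int_\Omega f\,dx=|\Omega|$, we look for a map $\phi:\overline\Omega\to\overline\Omega$ such that
\begin{subequations}\label{Problem}
\begin{align}
\det\nabla\phi&=f&&\text{in }\Omega,\label{Equation}\\
\phi&=\id&&\text{on }\partial\Omega.
\end{align}
\end{subequations}
An injective solution transports the measure $f\,dx$ to the Lebesgue measure. There are many solutions, and the question is how regular the best of them is.

For regular data a full derivative is gained. This goes back to Moser \cite{Moser} and Dacorogna and Moser \cite{DM} for smooth and H\"older continuous $f$, and to Ye \cite{Ye} for $f$ in a Sobolev algebra. The gain fails for continuous $f$: by Burago and Kleiner \cite{BK} and McMullen \cite{McM}, there need not be a bi-Lipschitz solution. Rivi\`ere and Ye \cite{RY} found H\"older continuous solutions for bounded and BMO data which stay away from zero. If the boundary condition is dropped, optimal transport between convex domains gives solutions in $W^{1,q}_{loc}$ for all finite $q$ when $f$ is continuous and positive \cite{Caf}, and for some $q>1$ when $f$ and $1/f$ are bounded \cite{DFS,Schmidt}.

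Fischer and Kneuss \cite{FK} recorded as open, for every $p\leq\infty$, whether $L^p$ data admit a solution of \eqref{Problem} in any Sobolev space at all. They solved the \emph{inequality} $\det\nabla\phi\geq f$ in the plane, for $\int_\Omega f\,dx<|\Omega|$, with $\phi\in W^{1,q}$ and $q<(p+1)/2$. The later results on the equation which are closest to ours are negative. Guerra, Koch and Lindberg \cite{GKL} proved that for generic $f\in L^p$ bounded away from zero, \eqref{Problem} has no solution in the natural space $W^{1,dp}$. Suragan \cite{Sur}, answering a question of Coifman, Lions, Meyer and Semmes \cite{CLMS}, constructed a continuous sign-changing $f$ for which \eqref{Equation} has no local solution in $W^{1,d}$.

We prove existence in all dimensions. Suppose that $f\in L^p(\Omega)$, $1<p\leq\infty$, and that $f^{-\sigma}\in L^1(\Omega)$ for some $\sigma>0$, however small.
\begin{itemize}
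\item For every $q<p$, problem \eqref{Problem} has a homeomorphic solution in $W^{1,q}$ (Theorem~\ref{ThmLp}). This is false for $q>p$.
\item If $f$ is bounded near $\partial\Omega$, the same holds for every $q<dp$ (Theorem~\ref{ThmInterior}). This is false for $q>dp$.
\end{itemize}
For $q<d$ the notion of solution matters. Koumatos, Rindler and Wiedemann \cite{KRW} showed that the pointwise equation is then very flexible and carries no information on volumes. Our solutions satisfy \eqref{Equation} almost everywhere, in the sense of distributions, and in the sense of the change of variables formula.

Here is the strategy. Write $x=(y,t)\in\R^{d-1}\times\R$. The map $(y,w(y,t))$ has Jacobian $\partial_tw$, but the primitive $w=\int f\,dt$ is in general not differentiable in $y$. We therefore first displace the horizontal slices along a random path with velocity of order $L$. A bounded density then agrees with the vertical derivative of a Lipschitz function up to an $L^1$ error of about $1/L$. We shake again, only where the error is not small relative to the density, and so on. Since all shakings are horizontal, their velocities add up, whereas the gains multiply. An error $L^{-N}$ thus costs a Lipschitz constant $C_NL$, for any $N$.

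The lower bound of the density enters this procedure only through a logarithm. As a result, all finite exponents $q$ are reached for bounded densities which may degenerate at any polynomial rate (Theorem~\ref{ThmBounded}). This is the key to $L^p$ data, even to those with $\inf f>0$: a solution of the Jacobian inequality makes the density bounded, but it overshoots and leaves nearly empty regions, which have to be compressed without loss of integrability.

Several ingredients are borrowed. The iterated stretching of superlevel sets in Proposition~\ref{PropBoundary} is the scheme of \cite{FK}, where the stretching maps come from the planar covering theorem of Alberti, Cs\"ornyei and Preiss \cite{ACP}. In higher dimensions, G\'asp\'ar \cite{Gas} recently solved Laczkovich's problem by means of proximal maps and generalized strips. Lemma~\ref{LemmaConvex} below is a statement of this kind, and we claim no novelty for it. The Fourier estimate \eqref{Averaging} is in the spirit of velocity averaging \cite{GLPS} and of averaging along irregular curves \cite{CG}. We also use the Lipschitz truncation of Acerbi and Fusco \cite{AF} and Moser's flow method.

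\smallskip
{\bf Notation.}
\begin{itemize}
\item Domains are open and connected, and $d\geq2$. We write $|E|$ for the Lebesgue measure of a set and $|F|$ for the operator norm of a matrix.
\item For an open set $U$ we put $\varrho_U:=\dist(\cdot,\R^d\setminus U)$. The uncentered maximal operator is $\mathcal M$.
\item $H:=\R^{d-1}\times(0,\infty)$. Balls are denoted by $B(x,r)$ in $\R^d$ and by $D(y,r)$ in $\R^{d-1}$.
\item For an invertible map $\psi$, the transported density is $\psi_\#f:=(f/\det\nabla\psi)\circ\psi^{-1}$.
\item The constants $c,C>0$ may change from line to line.
\end{itemize}

\section{Main results}
\begin{definition}
A positive function $f\in L^1(\Omega)$ is \emph{admissible} if $\int_\Omega f\,dx=|\Omega|$ and $f^{-\sigma}\in L^1(\Omega)$ for some $\sigma>0$. By $\Hom^q(\Omega)$ we denote the set of homeomorphisms $\phi$ of $\overline\Omega$ which belong to $W^{1,q}(\Omega;\R^d)$, equal the identity on $\partial\Omega$, and satisfy $\det\nabla\phi>0$ a.\,e.\ and
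\begin{align}\label{ChangeOfVariables}
|\phi(E)|=\int_E\det\nabla\phi\,dx\qquad\text{for all Borel sets }E\subset\Omega.
\end{align}
\end{definition}
For $q>d$, condition \eqref{ChangeOfVariables} follows from the others by the area formula.

\begin{theorem}\label{ThmLp}
Let $\Omega\subset\R^d$ be a bounded $C^{1,1}$ domain, let $1<q<p\leq\infty$, and let $f\in L^p(\Omega)$ be admissible. Then there is $\phi\in\Hom^q(\Omega)$ with $\det\nabla\phi=f$ a.\,e. Moreover $\phi^{-1}\in W^{1,1}(\Omega;\R^d)$, $\adj\nabla\phi\in L^1(\Omega)$, and
\begin{align}\label{Distributional}
-\frac1d\int_\Omega\langle\adj\nabla\phi\cdot\phi,\nabla\zeta\rangle\,dx=\int_\Omega f\zeta\,dx\qquad\text{for all }\zeta\in C_c^\infty(\Omega).
\end{align}
\end{theorem}

The loss of the factor $d$ in the exponent is caused by the boundary alone.

\begin{theorem}\label{ThmInterior}
Let $\Omega\subset\R^d$ be a bounded $C^{1,1}$ domain, let $1<p\leq\infty$, and let $f\in L^p(\Omega)$ be admissible and bounded near $\partial\Omega$. Then for every $1\leq q<dp$ there is $\phi\in\Hom^q(\Omega)$ with $\det\nabla\phi=f$ a.\,e.
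\end{theorem}

\begin{remark}
(i) Theorem~\ref{ThmLp} fails for $q>p$, even if $\inf f>0$; see Proposition~\ref{PropSharp}. Theorem~\ref{ThmInterior} fails for $q>dp$ because $f\leq|\nabla\phi|^d$.

(ii) Let $f\in L^p_{loc}$, $p>1$, be positive with $f^{-\sigma}\in L^1_{loc}$. Restrict $f$ to a ball and extend it by a suitable constant to a larger ball. By Theorem~\ref{ThmInterior}, $f$ is locally the Jacobian of a $W^{1,q}$ homeomorphism for each $q<dp$, in particular for $q=d$. The phenomenon found in \cite{Sur} therefore does not occur for such data.

(iii) If $d=2$ and $\inf f>0$, then also $\phi^{-1}\in W^{1,q}$, since $\int_\Omega|\nabla\phi^{-1}|^q\,dx=\int_\Omega|\nabla\phi|^qf^{1-q}\,dx$.

(iv) Our solution depends on $q$. We do not decide the endpoints $q=p$ and $q=dp$ for finite $p$, nor the case in which no negative power of $f$ is integrable.
\end{remark}

Both theorems are deduced from the case of bounded data. Note that the range of $q$ below does not depend on $\sigma$.

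\begin{theorem}\label{ThmBounded}
Let $\Omega\subset\R^d$ be a bounded Lipschitz domain and let $f\in L^\infty(\Omega)$ be admissible. Then for every $1\leq q<\infty$ there is $\phi\in\Hom^q(\Omega)$ with $\det\nabla\phi=f$ a.\,e.
\end{theorem}

The shaking construction enters through the next two results. The first is used for Theorem~\ref{ThmBounded}, the second for Theorem~\ref{ThmInterior}.

\begin{theorem}\label{ThmHalfSpace}
For all $1\leq q<\infty$ and $0<\eps<1$ there is $\delta=\delta(d,q,\eps)>0$ with the following property. Let $P\subset\overline H$ be compact with diameter at most $1$, and let $h\in L^\infty(H)$ be positive with
\begin{align*}
h=1\text{ outside }P,\qquad\|h-1\|_{L^1}\leq\delta,\qquad\int_Ph^{-2d}\,dx<\infty.
\end{align*}
Then there is a homeomorphism $\phi$ of $\overline H$ with $\phi-\id\in W^{1,q}(H;\R^d)$ and $|\phi-\id|\leq\eps$, equal to the identity on $\partial H$ and outside the $\eps$-neighborhood of $P$, such that
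\begin{align*}
e^{-\eps}h\leq\det\nabla\phi\leq e^\eps h\qquad\text{a.\,e.\ in }H.
\end{align*}
\end{theorem}

\begin{theorem}\label{ThmStretch}
For all $0<\gamma<1$ and $N\geq1$ there is $K_0=K_0(d,\gamma,N)$ with the following property. For every $K\geq K_0$ and every bounded measurable $E\subset\R^d$ there are a bi-Lipschitz map $\phi$ of $\R^d$ and a set $E'\subset E$ with $|E'|\leq K^{-N}|E|$ such that
\begin{align*}
|\nabla\phi|\leq K^{1+\gamma},\qquad\det\nabla\phi&\geq K^{-\gamma}&&\text{a.\,e.\ in }\R^d,\\
\det\nabla\phi&\geq K^{d-\gamma}&&\text{a.\,e.\ in }E\setminus E'.
\end{align*}
The set $\{\phi\neq\id\}$ has measure at most $K^{d+\gamma}|E|$ and lies within distance $K^3|E|^{1/d}$ of $E$.
\end{theorem}

\section{The prescribed Jacobian equation in the $L^p$ case}
In this section we derive Theorems \ref{ThmLp} and \ref{ThmInterior} from Theorems \ref{ThmBounded} and \ref{ThmStretch}. Each time we find a map $\psi$ which improves the density, solve $\det\nabla\varphi=\psi_\#f$, and take $\phi=\varphi\circ\psi$.

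\begin{lemma}\label{LemmaComposition}
Let $\Omega$ be a bounded Lipschitz domain, $1\leq q<q_1<\infty$, and $\psi\in\Hom^{q_1}(\Omega)$.

(i) Suppose $(\det\nabla\psi)^{-\sigma}\in L^1$. There is $\bar q=\bar q(d,q,q_1,\sigma)>d$ such that for every $\varphi\in\Hom^{\bar q}(\Omega)$ we have $\varphi\circ\psi\in\Hom^q(\Omega)$, and the chain rule holds a.\,e.

(ii) If $f$ is admissible and $\det\nabla\psi\in L^{1+\gamma}$ for some $\gamma>0$, then $\psi_\#f$ is admissible.
\end{lemma}
\begin{proof}
(i) Put $J=\det\nabla\psi$ and $\theta=\sigma/(1+\sigma)$. For $F\geq0$, H\"older's inequality and \eqref{ChangeOfVariables} give
\begin{align*}
\int_\Omega F(\psi)\,dx\leq\Big(\int_\Omega F^{1/\theta}\,dx\Big)^\theta\Big(\int_\Omega J^{-\sigma}\,dx\Big)^{1-\theta}.
\end{align*}
If $1/(\theta\bar q)+1/q_1\leq1/q$, the linear map $G\mapsto G(\psi)\nabla\psi$ is therefore bounded from $L^{\bar q}$ to $L^q$. Smooth approximation of $\varphi$ yields $\varphi\circ\psi\in W^{1,q}$ and the chain rule. The other properties follow at once.

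(ii) By H\"older's inequality, $\int_\Omega(\psi_\#f)^{-s}\,dx=\int_\Omega f^{-s}J^{1+s}\,dx$ is finite for small $s>0$.
\end{proof}

\subsection{Data which may be unbounded at the boundary}
The next lemma is proved in Appendix~\ref{AppField}. What matters is that the measure of the support is linear in $|M|$.

\begin{lemma}\label{LemmaField}
Let $\Omega$ be a bounded $C^{1,1}$ domain. There are $c,C>0$ such that, for $0<\eps\leq c$ and measurable $M\subset\Omega$ with $|M|\leq c\eps^{2d}$, there is a Lipschitz field $v:\R^d\to\R^d$ which vanishes outside $\Omega$ and satisfies, almost everywhere,
\begin{align*}
|\nabla v|\leq C,\qquad\tfrac12(\nabla v+\nabla v^T)\geq-\eps\Id,\qquad\dv v\geq\tfrac14\text{ on }M,
\end{align*}
as well as $|\{v\neq0\}|\leq C\eps^{-2d}|M|$.
\end{lemma}

\begin{proposition}\label{PropBoundary}
Let $\Omega$ be a bounded $C^{1,1}$ domain, $1<q<p<\infty$, and $0\leq f\in L^p(\Omega)$. Then there is $\psi\in\Hom^q(\Omega)$ such that $\psi^{-1}$ is $2$-Lipschitz, $\psi_\#f$ is bounded, and $\det\nabla\psi\in L^{1+\gamma}$ for some $\gamma>0$. It is the limit, uniformly and in $W^{1,q}$, of bi-Lipschitz maps $\psi_j$ with $2$-Lipschitz inverses whose Jacobians are bounded in $L^{1+\gamma}$.
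\end{proposition}
\begin{proof}
\textit{Step 1 (the stretching maps).}
Let $\tau\geq1$ and $\eps_j:=\eps_1/j^2$, with $\eps_1\leq c$ so small that $\tau\sum_j\eps_j\leq1/2$. If $v_j$ is given by Lemma~\ref{LemmaField} for $\eps_j$ and a set $M_j$, then $\phi_j:=\id+\tau v_j$ satisfies
\begin{align*}
\langle\phi_j(x)-\phi_j(x'),x-x'\rangle\geq(1-\tau\eps_j)|x-x'|^2.
\end{align*}
So $\phi_j$ is a bi-Lipschitz map of $\R^d$ which fixes the complement of $\Omega$. Any composition $u$ of distinct maps $\phi_j$ has a $2$-Lipschitz inverse, whence
\begin{align}\label{SingularValues}
\det\nabla u\geq2^{1-d}|\nabla u|\geq2^{-d},\qquad|\adj\nabla u|\leq2\det\nabla u.
\end{align}
Moreover $|\nabla\phi_j|\leq C_0\tau$, and $\det\nabla\phi_j\geq c_0\tau$ on $M_j$ because the trace of $\nabla\phi_j$ is at least $\tau/4$ there. Here $c_0,C_0$ do not depend on $\tau$. We fix $\tau$ with
\begin{align}\label{ChoiceTau}
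1<(C_0\tau)^{q-1}<(c_0\tau)^{p-1}.
\end{align}

\textit{Step 2 (iteration).}
Let $\Lambda>0$. Put $\psi_0:=\id$, $\psi_j:=\phi_j\circ\psi_{j-1}$ and $J_j:=\det\nabla\psi_j$, where
\begin{align*}
M_j:=\psi_{j-1}(A_j),\qquad A_j:=\{f>\Lambda J_k\text{ for }k=0,\dots,j-1\}.
\end{align*}
On $A_j$ we have $J_{j-1}\geq(c_0\tau)^{j-1}$, so that
\begin{align*}
|M_j|\leq\int_{A_j}(f/\Lambda)^pJ_{j-1}^{1-p}\,dx\leq\Lambda^{-p}\|f\|_{L^p}^p(c_0\tau)^{-(p-1)(j-1)}.
\end{align*}
For large $\Lambda$, Lemma~\ref{LemmaField} is thus applicable at every step, and $N_j:=\{v_j\neq0\}$ satisfies $|N_j|\leq Cj^{4d}(c_0\tau)^{-(p-1)j}$.

\textit{Step 3 (the limit).}
We have $\|\psi_j-\psi_{j-1}\|_{L^\infty}\leq C|N_j|^{1/d}$. By \eqref{SingularValues} and $\phi_j(N_j)=N_j$,
\begin{align*}
\int_\Omega|\nabla\psi_j-\nabla\psi_{j-1}|^q\,dx&\leq C\int_{\psi_{j-1}^{-1}(N_j)}|\nabla\psi_{j-1}|^{q-1}J_{j-1}\,dx\leq C(C_0\tau)^{(q-1)j}|N_j|,\\
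\int_\Omega(J_j^{1+\gamma}-J_{j-1}^{1+\gamma})\,dx&\leq(C_0\tau)^{d\gamma j}|N_j|.
\end{align*}
By \eqref{ChoiceTau}, all three bounds decay exponentially if $\gamma$ is small. Hence $\psi_j$ converges uniformly and in $W^{1,q}$ to a homeomorphism $\psi$ with $2$-Lipschitz inverse, and $J_j$ is bounded in $L^{1+\gamma}$. It follows that $J_j\to\det\nabla\psi$ in $L^1$, so \eqref{ChangeOfVariables} passes to the limit. Finally, almost every $x$ leaves the sets $A_j$, that is, $f(x)\leq\Lambda J_k(x)$ for some $k$. By \eqref{SingularValues} this gives $f\leq2^d\Lambda\det\nabla\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLp}]
We may assume $p<\infty$. Take $q_1\in(q,p)$, let $\psi\in\Hom^{q_1}(\Omega)$ be given by Proposition~\ref{PropBoundary}, and let $\bar q=\bar q(d,q,q_1,1)$. The density $\psi_\#f$ is bounded and admissible. Theorem~\ref{ThmBounded} provides $\varphi\in\Hom^{\bar q}(\Omega)$ with $\det\nabla\varphi=\psi_\#f$. By Lemma~\ref{LemmaComposition}, $\phi:=\varphi\circ\psi$ belongs to $\Hom^q(\Omega)$ and has Jacobian $f$.

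A $W^{1,d}$ homeomorphism with a.\,e.\ positive Jacobian has a $W^{1,1}$ inverse \cite[Chapter 5]{HK}. This applies to $\varphi$, and so $\phi^{-1}=\psi^{-1}\circ\varphi^{-1}\in W^{1,1}$.

To prove \eqref{Distributional}, take smooth maps $\varphi_k\to\varphi$ in $W^{1,\bar q}$. For the Lipschitz maps $\varphi_k\circ\psi_j$, the distributional and the pointwise Jacobian agree. We can let $j\to\infty$ in this identity, since $\det\nabla\psi_j$ and $\adj\nabla\psi_j$ are equi-integrable by \eqref{SingularValues}. We can then let $k\to\infty$, because $|\adj\nabla\psi|\leq2\det\nabla\psi$ and \eqref{ChangeOfVariables} give
\begin{align*}
\|\adj\nabla(\varphi_k\circ\psi)-\adj\nabla\phi\|_{L^1}\leq2\|\adj\nabla\varphi_k-\adj\nabla\varphi\|_{L^1}\to0,
\end{align*}
and likewise for the determinants.
\end{proof}

That the boundary obstructs the natural regularity was discovered in \cite{GKL}. For completeness we include a short argument which covers all $q>p$.

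\begin{proposition}\label{PropSharp}
Let $\Omega$ be a bounded $C^{1,1}$ domain and $1<p<q<\infty$. There is an admissible $f\in L^p(\Omega)$ with $\inf f>0$ which is not the Jacobian of any $\phi\in\Hom^q(\Omega)$.
\end{proposition}
\begin{proof}
Take $1/q<a<1/p$ and let $f$ be the multiple of $\varrho_\Omega^{-a}$ with mean one. Suppose that $\phi$ is a solution. For small $s$, the layer $\{s<\varrho_\Omega<2s\}$ carries mass of order $s^{1-a}$. By \eqref{ChangeOfVariables}, at most half of this mass is sent into $\{\varrho_\Omega<cs^{1-a}\}$ if $c$ is small. So $|\phi-\id|\geq cs^{1-a}$ on a part of the layer of measure at least $cs$. This gives $\int_\Omega|\phi-\id|^q\varrho_\Omega^{-q}\,dx\geq cs^{1-aq}\to\infty$ as $s\to0$, which contradicts Hardy's inequality.
\end{proof}

\subsection{Data which are bounded near the boundary}
We now use Theorem~\ref{ThmStretch} and treat the superlevel sets from the top down. At each step we stretch everything that has been moved before. In this way large gradients occur essentially only where the Jacobian is large.

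\begin{proposition}\label{PropInterior}
Let $\Omega$ be a bounded Lipschitz domain, $d<q<dp<\infty$ and $d<m<\infty$. Let $0\leq f\in L^p(\Omega)$ be bounded near $\partial\Omega$. Then there is $\psi\in\Hom^q(\Omega)$ with
\begin{align}\label{Residual}
\int_\Omega(1+f)^m(\det\nabla\psi)^{1-m}\,dx<\infty.
\end{align}
\end{proposition}
\begin{proof}
\textit{Step 1 (parameters).}
Fix $r\in(q,dp)$ and $\kappa:=(r-q)/4$. Choose $0<\gamma<1/4$ and then $N$ such that
\begin{align*}
q(1+\gamma)-\frac r{1+\gamma}\leq-2\kappa,\qquad3dm\gamma<\kappa,\qquad\frac{N\gamma}4>dm+d.
\end{align*}
In particular $d+\gamma<r$. For a large $\lambda_0$ and $j\geq1$ put
\begin{align*}
\lambda_j:=\lambda_{j-1}^{1+\gamma},\qquad K_j:=\lambda_j/\lambda_{j-1},\qquad F_j:=\{f>\lambda_j^d\}.
\end{align*}
Then $\lambda_j^{\gamma/2}\leq K_j\leq\lambda_j^\gamma$. If $\lambda_0$ is large, $|F_j|\leq\frac12\lambda_j^{-r}$.

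\textit{Step 2 (the construction).}
Fix $n$ and let $G_{n+1}:=\emptyset$. For $j=n,\dots,1$ put $E_j:=F_j\cup G_{j+1}$, let $\phi_j$ and $E_j'$ be given by Theorem~\ref{ThmStretch} for $E_j$ and $K_j$, and put $G_j:=E_j\cup\{\phi_j\neq\id\}$. For large $\lambda_0$, downward induction gives
\begin{align*}
|E_j|\leq\lambda_j^{-r},\qquad|G_j|\leq2K_j^{d+\gamma-r}\lambda_{j-1}^{-r}\leq\tfrac12\lambda_{j-1}^{-r}.
\end{align*}
All $G_j$ lie within distance $\sum_j\lambda_j^{3\gamma-1}$ of $F_1$, hence in a compact subset of $\Omega$ if $\lambda_0$ is large. The sets $G_j$ decrease in $j$, and $\phi_k(G_j)=G_j$ for $k\geq j$.

Let $\psi_n:=\phi_1\circ\dots\circ\phi_n$ and $J_n:=\det\nabla\psi_n$. Outside $G_1$ we have $\psi_n=\id$. On $G_j\setminus G_{j+1}$ the maps $\phi_{j+1},\dots,\phi_n$ are the identity, so $|\nabla\psi_n|\leq\lambda_j^{1+\gamma}$ there. Consequently
\begin{align}\label{CascadeBound}
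\int_\Omega|\nabla\psi_n|^q\,dx\leq|\Omega|+\sum_j\lambda_j^{-2\kappa},\qquad|\psi_n(G_j\setminus G_{j+1})|\leq\lambda_j^{-2\kappa}.
\end{align}

\textit{Step 3 (the Jacobian).}
Let $x\in G_j\setminus G_{j+1}$. For $1\leq k<j$, the point $x_k:=\phi_{k+1}\circ\dots\circ\phi_n(x)$ lies in $G_{k+1}\subset E_k$. Let $i$ be the largest $k<j$ with $x_k\in E_k'$, and let $i=0$ if there is none. This splits $G_j\setminus G_{j+1}$ into sets $X_{j,i}$. Put $f_n:=\min\{f,\lambda_{n+1}^d\}$. On $X_{j,i}$ we have $f_n\leq\lambda_{j+1}^d$ and $J_n\geq\lambda_j^{-\gamma}(\lambda_{j-1}/\lambda_i)^d$, and therefore
\begin{align*}
\mathcal D_n:=\frac{1+f_n+|\nabla\psi_n|^d}{J_n}\leq3\lambda_j^{3d\gamma}\lambda_i^d.
\end{align*}
For $i\geq1$ the set $\psi_n(X_{j,i})$ is contained in $\phi_1\circ\dots\circ\phi_i(E_i')$, whose measure is at most $\lambda_i^{2d-N\gamma/2}$. Taking the geometric mean with \eqref{CascadeBound}, we get $|\psi_n(X_{j,i})|\leq C\lambda_j^{-\kappa}\lambda_i^{d-N\gamma/4}$ for all $i\geq0$. Outside $G_1$ we have $\mathcal D_n\leq2+\lambda_1^d$. Hence, uniformly in $n$,
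\begin{align}\label{DistortionBound}
\int_\Omega\mathcal D_n^mJ_n\,dx\leq C+C\sum_{j,i}\lambda_j^{3dm\gamma-\kappa}\lambda_i^{dm+d-N\gamma/4}\leq C.
\end{align}

\textit{Step 4 (the limit).}
Since $|(\nabla\psi_n)^{-1}|\leq|\nabla\psi_n|^{d-1}/J_n\leq\mathcal D_n$, the inverses $\psi_n^{-1}$ are bounded in $W^{1,m}$. A subsequence of $\psi_n$ therefore converges, uniformly and weakly in $W^{1,q}$, to a homeomorphism $\psi$. The Jacobians converge weakly in $L^{q/d}$ to $\det\nabla\psi$. As $J\mapsto J^{1-m}$ is convex, \eqref{DistortionBound} and monotone convergence give \eqref{Residual}. In particular $\det\nabla\psi>0$ a.\,e.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmInterior}]
We may assume $p<\infty$ and $q>d$. Take $q_1\in(q,dp)$, $\bar q=\bar q(d,q,q_1,1)$ and $m=\bar q+1$. Let $\psi\in\Hom^{q_1}(\Omega)$ be given by Proposition~\ref{PropInterior}. By \eqref{Residual}, $1/\det\nabla\psi\in L^1$ and $\psi_\#f\in L^m$. By Lemma~\ref{LemmaComposition}, $\psi_\#f$ is admissible. Theorem~\ref{ThmLp} gives $\varphi\in\Hom^{\bar q}(\Omega)$ with Jacobian $\psi_\#f$, and $\phi=\varphi\circ\psi$ is the required map.
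\end{proof}

\section{The prescribed Jacobian equation in the $L^\infty$ case}
We now derive Theorem~\ref{ThmBounded} from Theorem~\ref{ThmHalfSpace}. The relative error left by the latter is removed by the following lemma, proved in Appendix~\ref{AppFlow}.

\begin{lemma}\label{LemmaFlow}
Let $\Omega$ be a bounded Lipschitz domain and $d<q<\infty$. There is $\eps_0>0$ such that every measurable $g$ with $\int_\Omega g\,dx=|\Omega|$ and $|g-1|\leq\eps_0$ is the Jacobian of a map in $\Hom^q(\Omega)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ThmBounded}]
\textit{Step 1 (parameters).}
There are $C_\Omega\geq1$ and $0<r_0\leq1/(4C_\Omega)$ with the following property. For each $x_0\in\overline\Omega$ there is a $C_\Omega$-bi-Lipschitz map $\Gamma$ of $\R^d$ with Jacobian $1$ such that
\begin{align*}
\Gamma(\Omega\cap B(x_0,3r_0))=H\cap\Gamma(B(x_0,3r_0)).
\end{align*}
Indeed, one composes a rigid motion with a map $(y,t)\mapsto(y,t-a(y))$. Partition $\Omega$ into $m$ measurable pieces, each contained in a ball $B(x_0,r_0)$ with $x_0\in\overline\Omega$.

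Let $f^{-\sigma}\in L^1$, fix an integer $l\geq2d/\sigma$, and put $n:=lm$ and $q_k:=q+n+1-k$. Let $\bar q$ be the largest of the exponents $\bar q(d,q_{k+1},q_k,\sigma)$, $0\leq k\leq n$. Take $\eps_0\leq1/2$ from Lemma~\ref{LemmaFlow} for $\bar q$. Choose $\eps>0$ with $e^{n\eps}\leq1+\eps_0$ and $nC_\Omega\eps<r_0$, and let $\delta=\delta(d,\bar q,\eps)$ be as in Theorem~\ref{ThmHalfSpace}.

\textit{Step 2 (smoothing).}
Choose a smooth positive $g$, equal to $1$ near $\partial\Omega$, with $\int_\Omega g\,dx=|\Omega|$ and $\|f-g\|_{L^1}\leq\delta/2$. By Moser's theorem, $g$ is the Jacobian of a smooth diffeomorphism $u$ of $\overline\Omega$ which is the identity near $\partial\Omega$. The density $u_\#f$ is bounded, admissible with the same $\sigma$, and $\|u_\#f-1\|_{L^1}=\|f-g\|_{L^1}$. It suffices to solve the problem for $u_\#f$. So we may assume $\|f-1\|_{L^1}\leq\delta/2$.

\textit{Step 3 (factorization).}
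Write $f=h_1\cdots h_n$, where each $h_k$ equals $f^{1/l}$ on one piece and $1$ elsewhere. Starting from $\psi_0=\id$, we construct $\psi_k\in\Hom^{q_k}(\Omega)$ with
\begin{align*}
|\psi_k-\id|\leq kC_\Omega\eps,\qquad e^{-k\eps}\leq\frac{\det\nabla\psi_k}{h_1\cdots h_k}\leq e^{k\eps}.
\end{align*}
In particular $(\det\nabla\psi_k)^{-\sigma}\in L^1$.

Given $\psi_{k-1}$, let $h:=h_k\circ\psi_{k-1}^{-1}$. This function is bounded and equals $1$ outside some $B(x_0,2r_0)$. Also $h^{-2d}\in L^1$, since $2d/l\leq\sigma$ and $\det\nabla\psi_{k-1}$ is bounded. Finally, $|s^{1/l}-1|s^{i/l}\leq|s-1|$ for $s>0$ and integers $0\leq i<l$, so that
\begin{align*}
\|h-1\|_{L^1}=\int_\Omega|h_k-1|\det\nabla\psi_{k-1}\,dx\leq2\|f-1\|_{L^1}\leq\delta.
\end{align*}
We apply Theorem~\ref{ThmHalfSpace} in the chart $\Gamma$. The resulting map is the identity outside a compact subset of $B(x_0,3r_0)$, and so defines $\varphi\in\Hom^{\bar q}(\Omega)$ with $|\varphi-\id|\leq C_\Omega\eps$ and $e^{-\eps}h\leq\det\nabla\varphi\leq e^\eps h$. By Lemma~\ref{LemmaComposition} we can take $\psi_k:=\varphi\circ\psi_{k-1}$.

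\textit{Step 4 (conclusion).}
We have $|(\psi_n)_\#f-1|\leq\eps_0$. By Lemma~\ref{LemmaFlow}, this density is the Jacobian of some $\varphi\in\Hom^{\bar q}(\Omega)$. Then $\varphi\circ\psi_n\in\Hom^q(\Omega)$ has Jacobian $f$.
\end{proof}

\section{The shaking construction}
This section proves Theorems \ref{ThmHalfSpace} and \ref{ThmStretch}. Section~\ref{SecRound} states the effect of one round of shaking. Sections \ref{SecInfinite} and \ref{SecFinite} deduce the theorems, and Sections \ref{SecPath} to \ref{SecProof} carry out the round. Unless stated otherwise, constants depend only on $d$.

\subsection{One round}\label{SecRound}
Let $P\subset\overline H$ be compact, $A\geq1$, $0<\mu\leq1\leq\Lambda\leq L$ and $\delta>0$. We call a pair of functions $(h,w)$ on $H$ a \emph{state of type} $(P,\Lambda,A,L,\mu,\delta)$ if $w$ is Lipschitz, $w(y,0)=0$, we have $h=1$ and $w=t$ outside $P$, and
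\begin{align*}
0\leq h\leq\Lambda,\qquad|\nabla_yw|\leq A,\qquad\mu\leq\partial_tw\leq L,\qquad\|h-\partial_tw\|_{L^1}\leq\delta.
\end{align*}
Then $T_w(y,t):=(y,w(y,t))$ is a bi-Lipschitz map of $\overline H$.

\begin{proposition}\label{PropRound}
There is $C_1=C_1(d)\geq2$ with the following property. Let $(h,w)$ be a state of type $(P,\Lambda,A,L,\mu,\delta)$, let $0<\eps\leq1/2$ and $0<\mu'\leq\mu/2$. Put $r:=C_1A\eps^{-1}\delta^{1/d}$. Then there are an open set $O\subset H$, a bi-Lipschitz map $\Phi(y,t)=(y+V(y,t),t)$ of $\overline H$, a function $h'$ and a Lipschitz function $w'$ such that:
\begin{itemize}
\item[(a)] $O$ lies within distance $r$ of $P$, and $\int_O\partial_tw\,dx\leq C_1\eps^{-d}\delta$.
\item[(b)] $V=0$ and $w'=w$ on $\overline H\setminus O$, and $h'=\partial_tw$ on $H\setminus O$. Everywhere $|V|\leq r$ and $|w'-w|\leq r$.
\item[(c)] $|\nabla_yV|\leq\eps$, $|\partial_tV|\leq L$, $e^{-\eps}\leq\det\nabla\Phi\leq e^\eps$ and $e^{-\eps}h\leq h'\circ\Phi\leq e^\eps h$.
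\item[(d)] $|\nabla_yw'|\leq C_1A/\eps$ and $\mu'\leq\partial_tw'\leq C_1L$.
\item[(e)] The new error satisfies
\begin{align*}
\|h'-\partial_tw'\|_{L^1}\leq C_1\eps^{-d-2}\frac\Lambda L\log^2\Big(\frac{2L}\mu\Big)\,\delta+2\|(\mu'-h')_+\|_{L^1}.
\end{align*}
\end{itemize}
\end{proposition}

We shall iterate this, starting from $h_0=h$ and $w_0=t$. Suppose that round $i$ uses the parameter $\eps_i$ and leads from a state $(h_i,w_i)$ of type $(P_i,\Lambda,A_i,L_i,\mu_i,\delta_i)$ to the next one by means of $\Phi_i$ and $O_i$. Here $P_{i+1}$ is the closed $r_i$-neighborhood of $P_i$ in $\overline H$. Assume that $\sum_i\eps_i\leq\eps/2\leq1/2$ and $L_{i+1}\geq C_1L_i$, and put
\begin{align*}
\Psi_k:=\Phi_{k-1}\circ\dots\circ\Phi_0,\qquad u_k:=T_{w_k}\circ\Psi_k.
\end{align*}
By (c), the Jacobian $\det\nabla\Psi_k$ and the ratio $(h_k\circ\Psi_k)/h$ lie in $[e^{-\eps/2},e^{\eps/2}]$. As the maps $\Phi_i$ preserve the coordinate $t$, we also have $|\nabla_y\Psi_k|\leq2$ and $|\partial_t\Psi_k|\leq1+2\sum_{i<k}L_i$. Therefore
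\begin{gather}
|\nabla_yu_k|\leq CA_k,\qquad|\partial_tu_k|\leq CA_kL_k,\label{IterGradient}\\
\det\nabla u_k=m_kh+R_k\quad\text{with}\quad e^{-\eps}\leq m_k\leq e^\eps,\quad\|R_k\|_{L^1}\leq\delta_k.\label{IterJacobian}
\end{gather}
Moreover $u_{k+1}=u_k$ outside $\Psi_k^{-1}(O_k)$, and $u_k=\id$ outside $\bigcup_{i<k}O_i$.

\subsection{Infinitely many rounds}\label{SecInfinite}
\begin{proof}[Proof of Theorem \ref{ThmHalfSpace}]
\textit{Step 1 (parameters).}
We may assume $q\geq2d^2$. Put $\gamma:=1/(50q)$, $\Lambda:=2\|h\|_{L^\infty}$, $\delta_0:=\delta$, and
\begin{align*}
\delta_{i+1}:=\delta_i^{1+\gamma},\quad\eps_i:=2^{-i-2}\eps,\quad A_i:=\delta_i^{-\gamma},\quad L_i:=\Lambda^2\delta_i^{-2\gamma},\quad\mu_i:=\delta_i^2.
\end{align*}
Note that $\delta_i\leq\delta^{1+\gamma i}$. If $\delta$ is small in terms of $d,q,\eps$, then for all $i$
\begin{align*}
A_{i+1}\geq C_1A_i/\eps_i,\qquad L_{i+1}\geq C_1L_i,\qquad\mu_{i+1}\leq\mu_i/2,\qquad\sum_ir_i\leq\eps/2.
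\end{align*}
In particular $|P_i|\leq C$. The right-hand side in (e), with $\mu'=\mu_{i+1}$, is at most
\begin{align*}
C_1\eps_i^{-d-2}\Lambda^{-1}\log^2(2\Lambda^2\delta_i^{-3})\,\delta_i^{1+2\gamma}+C\delta_{i+1}^2\leq\delta_{i+1}.
\end{align*}
The smallness of $\delta$ needed here does not depend on $\Lambda$, because $\Lambda^{-1}\log^2\Lambda$ is bounded. So the iteration can be continued indefinitely.

\textit{Step 2 (convergence).}
Now let constants depend on $h$. By (a), the set $\Sigma_i:=\Psi_i^{-1}(O_i)\subset P_{i+1}$ satisfies
\begin{align*}
\int_{\Sigma_i}h\,dx\leq C\int_{O_i}h_i\,dx\leq C\eps_i^{-d}\delta_i\leq C\delta_i^{1/2}.
\end{align*}
Since $1/h$ is integrable on bounded sets, the Cauchy--Schwarz inequality gives $|\Sigma_i|\leq C\delta_i^{1/4}$. By \eqref{IterGradient},
\begin{align*}
\|\nabla u_{i+1}-\nabla u_i\|_{L^q}\leq C\delta_{i+1}^{-3\gamma}\delta_i^{1/(4q)}\leq C\delta_i^{1/(8q)}.
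\end{align*}
Thus $u_i-\id$ converges in $W^{1,q}$ to some $\phi-\id$. The bounds for $\det\nabla\phi$ follow from \eqref{IterJacobian}. The assertions on the size and the support of $\phi-\id$ follow from (a) and (b).

\textit{Step 3 (injectivity).}
We use Ball's theorem \cite[Theorem 2]{Ball}: a $W^{1,s}$ map $\phi$ on a cube, $s>d$, with identity boundary values, $\det\nabla\phi>0$ a.\,e.\ and $\int|(\nabla\phi)^{-1}|^s\det\nabla\phi\,dx<\infty$ is a homeomorphism of the closed cube. Take a large cube in $H$ and $s=d+1$. The integrand is at most $C|\nabla\phi|^{d^2-1}h^{-d}$, which is integrable because $q\geq2d^2$ and $h^{-2d}$ is integrable.
\end{proof}

\subsection{Finitely many rounds}\label{SecFinite}
\begin{proof}[Proof of Theorem \ref{ThmStretch}]
We may assume $|E|>0$. Put $\gamma':=\gamma/(2d)$ and fix an integer $k$ with $k\gamma'/2\geq N+d+1$. In this proof constants depend on $d,\gamma,N$, and $K$ is large.

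\textit{Step 1 (one direction).}
Translate $E$ so that $\overline E\subset H$, and let $h:=1+(K-1)\chi_E$. We perform $k$ rounds with $\Lambda=2K$, $\eps_i=1/(2k)$ and
\begin{align*}
A_i=(2kC_1)^i,\qquad L_i=2C_1^iK^{1+\gamma'},\qquad\mu_i=2^{-i},\qquad\delta_i=K^{1-i\gamma'/2}|E|.
\end{align*}
This is allowed: the last term in (e) vanishes because $h_i\geq1/2$, and the first is at most $CK^{-\gamma'}(\log K)^2\delta_i\leq\delta_{i+1}$. Extend $u:=u_k$ by the identity to $\R^d$. Then
\begin{align}\label{OneDirection}
|\nabla_yu|\leq C,\qquad|\partial_tu|\leq CK^{1+\gamma'},\qquad\det\nabla u\geq2^{-k-1}.
\end{align}
By \eqref{IterJacobian}, $\det\nabla u\geq K/6$ on $E$ outside a set of measure at most $6\delta_k/K\leq6K^{-N-d-1}|E|$. By (a), the set $\{u\neq\id\}$ has measure at most $CK|E|$ and lies within distance $C(K|E|)^{1/d}$ of $E$.

\textit{Step 2 (all directions).}
For $0\leq i\leq d$ let $S_i$ be the diagonal matrix whose first $i$ entries are $K$ and whose other entries are $1$. Put $E_1:=E$. For $i=1,\dots,d$, apply Step 1 to the set $S_i^{-1}E_i$, with $x_i$ in the role of $t$. Call the resulting map $u^{(i)}$, and define
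\begin{align*}
\varphi_i:=S_i\circ u^{(i)}\circ S_i^{-1},\qquad E_{i+1}:=\varphi_i(E_i),\qquad\phi:=\varphi_d\circ\dots\circ\varphi_1.
\end{align*}
Right multiplication by $S_i^{-1}S_{i-1}$ divides the $i$-th column of a matrix by $K$. So \eqref{OneDirection} gives $|S_i^{-1}\nabla\varphi_i\,S_{i-1}|\leq CK^{\gamma'}$. Multiplying these $d$ matrices and using $S_0=\Id$ and $S_d=K\Id$, we obtain
\begin{align*}
|\nabla\phi|\leq CK^{1+d\gamma'}\leq K^{1+\gamma}.
\end{align*}
Since $E_{i+1}\subset E_i\cup\{\varphi_i\neq\id\}$, we have $|E_i|\leq CK^{i-1}|E|$. Hence $\{\phi\neq\id\}$ has measure at most $CK^d|E|$ and lies within distance $CK^2|E|^{1/d}$ of $E$. Each $\varphi_i$ has Jacobian at least $c$. Thus $\det\nabla\phi\geq c$, and the exceptional sets of the $d$ steps pull back to a set $E'\subset E$ with $|E'|\leq CK^{-N-1}|E|$. On $E\setminus E'$ we have $\det\nabla\phi\geq(K/6)^d$. For large $K$ the constants are absorbed.
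\end{proof}

\subsection{The random path}\label{SecPath}
We need a bounded Lipschitz path which decorrelates quickly and whose law does not depend on time.

\begin{lemma}\label{LemmaPath}
There is a random path $\beta:[0,\infty)\to[0,1]^{d-1}$ with $\beta(0)=0$ and $|\beta'|\leq C$ such that for all $s,s'\geq1$:
\begin{itemize}
\item $\beta(s)$ has a Lipschitz density $\kappa$ which does not depend on $s$, and $|\hat\kappa(\xi)|\leq C(1+|\xi|)^{-2}$;
\item $\beta(s)$ and $\beta(s')$ are independent if $|s-s'|\geq2$;
\item $|\E e^{i\xi\cdot(\beta(s)-\beta(s'))}|\leq C(1+|\xi|\min\{1,|s-s'|\})^{-2}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $U_1,U_2,\dots$ be independent and uniform on $[0,1]$. Let $\vartheta$ be the continuous function with $\vartheta(0)=0$ and slope $U_m$ on $[m-1,m]$, and put $b:=\dist(\vartheta,\mathbb Z)$.

Let $1\leq s<s'$. Modulo $1$, the variable $\vartheta(s)$ is uniform and independent of $(U_m)_{m\geq2}$. In particular $b(s)$ is uniform on $[0,1/2]$. We have $\vartheta(s')-\vartheta(s)=\sum_{m\geq2}c_mU_m$ with $0\leq c_m\leq1$. If $s'-s\geq2$, some $c_m$ equals $1$, so $b(s)$ and $b(s')$ are independent. In any case some $c_m$ is at least $\frac12\min\{1,s'-s\}$. Condition on $\vartheta(s)$ modulo $1$ and on the $U_l$ with $l\geq2$, $l\neq m$. Then $b(s')$ is a piecewise affine function of $U_m$ with slopes $\pm c_m$ and at most three pieces. Hence
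\begin{align*}
|\E e^{i\xi(b(s)-b(s'))}|\leq C(1+|\xi|\min\{1,s'-s\})^{-1}\qquad\text{for }\xi\in\R.
\end{align*}
Now let the coordinates of $\beta$ be independent, each the sum of two independent copies of $b$.
\end{proof}

\subsection{Approximate primitives}
We write $(\xi,\omega)$ for the frequency dual to $(y,t)$. Frequencies with $|\omega|\ll|\xi|$ are what prevents the vertical primitive from being differentiable in $y$. The next lemma treats every dyadic value of $|\omega|/|\xi|$ in its own geometry. This is why the length of the interval $I$, and later the lower bound $\mu$, appears only in a logarithm.

\begin{lemma}\label{LemmaPrimitive}
Let $r,\alpha,L>0$, $0<\eta\leq1$, and let $I$ be a compact interval of positive length. Let $G$ be a random real function in $L^2(\R^d)$ which vanishes outside $D(y_0,r)\times I$ and satisfies
\begin{align*}
\E\|G\|_{L^2}^2\leq L\alpha r^d,\qquad\E\int_{\{|\omega|\leq a|\xi|\}}|\hat G|^2\,d\xi\,d\omega\leq a\alpha r^d\quad\text{for all }a>0.
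\end{align*}
Then there is a random variable $\mathcal E$ with
\begin{align*}
\E\,\mathcal E\leq C\eta^{-1}\alpha r^d\log^2\Big(2+\frac{L|I|}{\alpha r}\Big)
\end{align*}
and, for each realization, a Lipschitz function $Z$ on $\R^d$ with
\begin{align*}
|Z|\leq\eta r,\qquad|\nabla_yZ|\leq\eta,\qquad|\partial_tZ|\leq L,\qquad\|G-\partial_tZ\|_{L^1}\leq\mathcal E.
\end{align*}
It vanishes for $t\leq\min I$ and for $|y-y_0|\geq2r$, and it does not depend on $t$ for $t\geq\max I$.
\end{lemma}
\begin{proof}
By scaling we may assume $r=1$ and $y_0=0$.

\textit{Step 1 (decomposition into cones).}
Put $a_k:=2^{-k}L$ and let $n\geq1$ be minimal with $a_n\leq\alpha/|I|$. Split $G=G_0+\dots+G_n+G_*$ by restricting $\hat G$ to the sets
\begin{align*}
\{|\omega|>a_0|\xi|\}\text{ for }G_0,\quad\{a_k|\xi|<|\omega|\leq a_{k-1}|\xi|\}\text{ for }G_k,\quad\{|\omega|\leq a_n|\xi|\}\text{ for }G_*.
\end{align*}
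Then $\E\|G_k\|_{L^2}^2\leq Ca_k\alpha$ for $0\leq k\leq n$, and $\E\|G_*\|_{L^2}^2\leq C\alpha^2/|I|$. The field with Fourier transform $(\xi/\omega,1)\hat G_k$ is curl-free. So there is $Z_k\in W^{1,2}_{loc}(\R^d)$ with $\partial_tZ_k=G_k$ and $\|\nabla_yZ_k\|_{L^2}\leq\|G_k\|_{L^2}/a_k$.

\textit{Step 2 (truncation).}
If $\nabla F\in L^2(\R^d)$ and $\lambda>0$, there is a $\lambda$-Lipschitz function $\tilde F$ with $\|\nabla F-\nabla\tilde F\|_{L^1}\leq C\|\nabla F\|_{L^2}^2/\lambda$. It is a Lipschitz extension of $F$ from the set $\{\mathcal M|\nabla F|\leq c\lambda\}$; see \cite{AF}. We apply this to $Z_k$ in the variables $(y,a_kt)$. In these variables the Dirichlet integral of $Z_k$ is at most $2\|G_k\|_{L^2}^2/a_k$, while $L^1$ norms of vertical derivatives are unchanged. We obtain $\tilde Z_k$ with
\begin{align*}
|\nabla_y\tilde Z_k|\leq\lambda,\qquad|\partial_t\tilde Z_k|\leq a_k\lambda,\qquad\|G_k-\partial_t\tilde Z_k\|_{L^1}\leq\frac{C\|G_k\|_{L^2}^2}{a_k\lambda}.
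\end{align*}
Take $\lambda:=c\eta/(n+1)$ and put $Y(y,t):=\sum_{k=0}^n(\tilde Z_k(y,t)-\tilde Z_k(y,\min I))$. Then $|\nabla_yY|\leq2c\eta$, $|\partial_tY|\leq cL$, and
\begin{align*}
\|G-\partial_tY\|_{L^1(D(0,2)\times I)}\leq\mathcal E_0:=C\sum_{k=0}^n\frac{\|G_k\|_{L^2}^2}{a_k\lambda}+C|I|^{1/2}\|G_*\|_{L^2}.
\end{align*}
By Step 1, $\E\,\mathcal E_0\leq Cn^2\alpha/\eta$.

\textit{Step 3 (cutoff).}
Let $m(t)$ be the mean of $Y(\cdot,t)$ over $D(0,2)\setminus D(0,1)$. Since $G$ vanishes there, $\int_I|m'|\,dt\leq C\mathcal E_0$. Also $|Y-m|\leq8c\eta$ on $D(0,2)\times I$. Let $\zeta(y):=\min\{1,(2-|y|)_+\}$, put $Z:=\zeta\,(Y-m)$ for $t\in I$, and extend $Z$ constantly in $t$. On $\R^{d-1}\times I$ we have $G-\partial_tZ=\zeta\,(G-\partial_tY+m')$. For small $c$, all claims follow with $\mathcal E=C\mathcal E_0$.
\end{proof}

\subsection{Carrying out the round}\label{SecProof}
\begin{proof}[Proof of Proposition \ref{PropRound}]
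Replacing the variable $y$ by $Ay$, we may assume $A=1$. Write $T:=T_w$ and denote points in the target of $T$ by $X=(y,z)$. Let $\eta:=c\eps$ with a small dimensional constant $c$.

\textit{Step 1 (the bad set).}
Let $\nu:=T_\#|h-\partial_tw|$, extended by zero to $\R^d$, so that $\|\nu\|_{L^1}\leq\delta$. Put
\begin{align*}
U:=\{\mathcal M\nu>\eta^d\},\qquad O:=T^{-1}(U\cap H).
\end{align*}
Then $|U|\leq C\eta^{-d}\delta$, and so $\varrho_U\leq C\delta^{1/d}/\eta$. Since $T$ is the identity outside $P$, the function $\nu$ vanishes outside $P$, and both $U$ and $O$ lie within distance $C\delta^{1/d}/\eta$ of $P$. This proves (a). Moreover
\begin{align}\label{OffO}
|h-\partial_tw|\leq\eta^d\,\partial_tw\qquad\text{a.\,e.\ in }H\setminus O.
\end{align}

Consider the maximal dyadic cubes $Q$ whose center $X_Q=(y_Q,z_Q)$ and side $\ell_Q$ satisfy $\varrho_U(X_Q)\geq100d\,\ell_Q$. They partition $U$. On $Q^+:=B(X_Q,30d\,\ell_Q)$ we have $70d\,\ell_Q\leq\varrho_U\leq231d\,\ell_Q$, so the balls $Q^+$ lie in $U$ and have bounded overlap. As a fixed dilate of $Q^+$ leaves $U$,
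\begin{align}\label{SmallError}
\int_{Q^+}\nu\,dX\leq C\eta^d\ell_Q^d.
\end{align}
Let $(\theta_Q)$ be a smooth partition of unity on $U$ with $\theta_Q$ supported in $B(X_Q,d\,\ell_Q)$. Let $0\leq\tilde\theta_Q\leq1$ be equal to $1$ on $B(X_Q,8d\,\ell_Q)$ and supported in $B(X_Q,9d\,\ell_Q)$. Both are chosen with gradient at most $C/\ell_Q$. From now on we keep only the cubes with $z_Q\geq-d\,\ell_Q$; for the others $\theta_Q$ vanishes on $H$.

\textit{Step 2 (the shaking).}
Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $[50,300]$ and supported in $[25,600]$. For $j\in\mathbb Z$ put $\chi_j:=\chi(2^{-j}\varrho_U/d)$. With independent copies $\beta_j$ of the path of Lemma~\ref{LemmaPath}, define
\begin{align*}
V(y,t):=\eta\sum_{j\in\mathbb Z}2^j\chi_j(T(y,t))\,\beta_j(2^{-j}Lt).
\end{align*}
At each point boundedly many terms are nonzero. Hence, for every realization,
\begin{align*}
|V|\leq C\eta\,\varrho_U(T),\qquad|\nabla_yV|\leq C\eta,\qquad|\partial_tV|\leq C\eta L,\qquad V(y,0)=0.
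\end{align*}
So $\Phi=(y+V,t)$ is bi-Lipschitz, maps $O$ onto itself, and satisfies the claims on $V$ and $\det\nabla\Phi$ in (b) and (c). If $\ell_Q=2^j$, then on $Q^+$ we have $\chi_j=1$, and $\chi_i=0$ for $|i-j|>C$. Thus on $T^{-1}(Q^+)$ the $j$-th term of $V$ translates each slice rigidly.

In Steps 3 and 4 we fix $Q$, write $\ell=\ell_Q=2^j$, and let $\theta$ be either $\theta_Q$ or $\tilde\theta_Q$. Let $R=d$ or $R=9d$ accordingly. Put
\begin{gather*}
g:=\theta(T)\,h,\qquad\Theta(y,t):=\int_0^{w(y,t)}\theta(y,z)\,dz,\\
I:=\{t\geq0:|w(y_Q,t)-z_Q|\leq18d\,\ell\}.
\end{gather*}
Then $\partial_t\Theta=\theta(T)\partial_tw$ and $|\nabla_y\Theta|\leq C$. The function $\theta(T)$ vanishes outside $D(y_Q,R\ell)\times I$, and $|I|\leq C\ell/\mu$. By \eqref{SmallError}, for every $y$,
\begin{align}\label{ColumnMass}
\int_Hg\,dx\leq C\ell^d,\qquad\int_{D(y,C\eta\ell)\times(0,\infty)}g\,dx\leq C(\eta\ell)^{d-1}\ell.
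\end{align}

\textit{Step 3 (the mean).}
For $X\in Q^+$ let $\mathcal K(\cdot\,;X)$ be the density of $\eta\sum_i2^i\chi_i(X)\beta_i(1)$. It is the convolution of a rescaled copy of $\kappa$, coming from the $j$-th term, with the law of the other terms. So it is supported in $D(0,C\eta\ell)$, and
\begin{align}\label{Kernel}
|\mathcal K|+\eta\ell\,|\nabla_y\mathcal K|+\ell\,|\nabla_X\mathcal K|\leq C(\eta\ell)^{1-d},
\end{align}
where $\nabla_y$ acts on the first argument. Define
\begin{align*}
\bar g(y,t):=\int\mathcal K(y-y';T(y',t))\,g(y',t)\,dy',\qquad\overline W(y,t):=\int_0^t\bar g(y,s)\,ds.
\end{align*}
Let $t_0:=C\ell/L$, with $C$ so large that for $t\geq t_0$ all paths $\beta_i$ which matter on $Q^+$ are evaluated at times at least $1$. Then $\bar g=\E\,\Phi_\#g$ for $t\geq t_0$. We claim that
\begin{align}\label{MeanBounds}
0\leq\partial_t\overline W\leq C\Lambda,\qquad|\nabla_y\overline W|\leq C/\eta,\qquad|\overline W-\Theta|\leq C\eta\ell.
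\end{align}
The first two bounds follow from $g\leq\Lambda$, \eqref{ColumnMass} and \eqref{Kernel}. For the third, replace $h$ by $\partial_tw$ in the definition of $\overline W$. By \eqref{SmallError} and \eqref{Kernel} the error is at most $C\eta\ell$. The substitution $z=w(y',s)$ turns the resulting integral into
\begin{align*}
\int\int_0^{w(y',t)}\mathcal K(y-y';(y',z))\,\theta(y',z)\,dz\,dy'.
\end{align*}
Here $|y'-y|\leq C\eta\ell$. Replacing $w(y',t)$ by $w(y,t)$ and $(y',z)$ by $(y,z)$ causes another error of at most $C\eta\ell$. What remains is $\Theta(y,t)$, because $\mathcal K(\cdot\,;X)$ has integral one.

\textit{Step 4 (the fluctuation).}
Let $G:=(\Phi_\#g-\bar g)\chi_{\{t\geq t_0\}}$. It has mean zero at each point and vanishes outside $D(y_Q,2R\ell)\times I$. Let $\Phi^\circ$ be defined like $\Phi$ but without the $j$-th term, and let $g^\circ:=\Phi^\circ_\#g$. This function is independent of $\beta_j$, and $\|g^\circ\|_{L^2}^2\leq C\Lambda\ell^d$ by \eqref{ColumnMass}. With $\mathcal F$ denoting the Fourier transform in $y$,
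\begin{align*}
\mathcal F(\Phi_\#g)(\xi,t)=e^{-i\eta\ell\,\xi\cdot\beta_j(Lt/\ell)}\,\mathcal Fg^\circ(\xi,t).
\end{align*}
In particular $\E\|G\|_{L^2}^2\leq C\Lambda\ell^d$.

Put $a_\xi(t):=(\E|\mathcal Fg^\circ(\xi,t)|^2)^{1/2}$. For $s,t\geq t_0$ we have
\begin{align*}
\big|\E\,\mathcal FG(\xi,t)\overline{\mathcal FG(\xi,s)}\big|\leq\frac{C\,a_\xi(t)\,a_\xi(s)}{(1+\eta L|\xi||t-s|)^2}.
\end{align*}
Indeed, the slices $G(\cdot,t)$ and $G(\cdot,s)$ are independent if $|t-s|\geq C\ell/L$, and then the left side is zero. Otherwise we write it as the mean of the product minus the product of the means of $\mathcal F(\Phi_\#g)$, and integrate over $\beta_j$ first. The third and the first property in Lemma~\ref{LemmaPath} bound these two terms. Schur's test now gives, for all $\omega$,
\begin{align}\label{Averaging}
\E|\hat G(\xi,\omega)|^2\leq\frac C{\eta L|\xi|}\int a_\xi(t)^2\,dt.
\end{align}
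Integrating over $\{|\omega|\leq a|\xi|\}$, we see that Lemma~\ref{LemmaPrimitive} applies with $r=2R\ell$ and $\alpha=C\Lambda/(\eta L)$.

Let $Z$ be the function which it provides, and put $W:=\overline W+Z$. Then $W$ vanishes for $t\leq\min I$ and for $|y-y_Q|\geq4R\ell$, and does not depend on $t$ for $t\geq\max I$. The same is true of $\Theta$. By \eqref{MeanBounds},
\begin{align}\label{WBounds}
|W-\Theta|\leq C\eta\ell,\qquad|\nabla_yW|\leq C/\eta,\qquad|\partial_tW|\leq CL.
\end{align}
The layer $\{t<t_0\}$ contributes at most $C\Lambda\ell^d/L$ to $\|\Phi_\#g-\partial_tW\|_{L^1}$. So this norm is bounded by a random variable with mean at most
\begin{align*}
C\eta^{-2}\frac\Lambda L\log^2\Big(\frac{2L}\mu\Big)\,\ell^d.
\end{align*}

\textit{Step 5 (gluing).}
Denote the objects belonging to $\theta_Q$ by $g_Q,\Theta_Q,W_Q$, those belonging to $\tilde\theta_Q$ by $\tilde g_Q,\tilde\Theta_Q,\tilde W_Q$, and the common interval by $I_Q$. Since $\sum_Q\ell_Q^d\leq|U|$, we can fix a realization with
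\begin{align}\label{TotalError}
\sum_Q\big(\|\Phi_\#g_Q-\partial_tW_Q\|_{L^1}+\|\Phi_\#\tilde g_Q-\partial_t\tilde W_Q\|_{L^1}\big)\leq C\eta^{-d-2}\frac\Lambda L\log^2\Big(\frac{2L}\mu\Big)\delta.
\end{align}

The difference $W_Q-\Theta_Q$ need not vanish for large $t$. We cancel it there by a small multiple of $\tilde W_Q$. For $|y-y_Q|\leq4d\,\ell_Q$ we have $\tilde\Theta_Q(y,\infty)\geq3d\,\ell_Q$, and hence $\tilde W_Q(y,\infty)\geq\ell_Q$. For these $y$ put
\begin{align*}
c_Q(y):=\frac{W_Q(y,\infty)-\Theta_Q(y,\infty)}{\tilde W_Q(y,\infty)},
\end{align*}
and put $c_Q:=0$ elsewhere. By \eqref{WBounds}, $c_Q$ is Lipschitz with $|c_Q|\leq C\eta$ and $|\nabla c_Q|\leq C/(\eta\ell_Q)$. The function $W_Q-\Theta_Q-c_Q\tilde W_Q$ vanishes for $t=0$ and outside $D(y_Q,4d\,\ell_Q)\times I_Q$, a set which $T$ maps into $Q^+$. By bounded overlap,
\begin{align*}
w^\flat:=w+\sum_Q(W_Q-\Theta_Q-c_Q\tilde W_Q)
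\end{align*}
is Lipschitz, vanishes for $t=0$, and satisfies
\begin{align}\label{FlatBounds}
|w^\flat-w|\leq\tfrac12\varrho_U(T),\qquad|\nabla_yw^\flat|\leq C/\eta,\qquad|\partial_tw^\flat|\leq CL.
\end{align}
Define
\begin{align*}
h':=\chi_{H\setminus O}\,\partial_tw+\sum_Q(\Phi_\#g_Q-c_Q\,\Phi_\#\tilde g_Q).
\end{align*}
Since $\sum_Q\partial_t\Theta_Q=\chi_O\,\partial_tw$, the norm $\|h'-\partial_tw^\flat\|_{L^1}$ is bounded by the right-hand side of \eqref{TotalError}. On $O$ we have
\begin{align*}
h'(\Phi)\det\nabla\Phi=\Big(1-\sum_Qc_Q(y+V)\,\tilde\theta_Q(T)\Big)h,
\end{align*}
and the sum is at most $C\eta$ in absolute value. Together with \eqref{OffO}, this completes the proof of (c).

\textit{Step 6 (restoring monotonicity).}
Put
\begin{align*}
w'(y,t):=\max_{0\leq s\leq t}\big(w^\flat(y,s)+\mu'(t-s)\big).
\end{align*}
Then (d) follows from \eqref{FlatBounds}. As $\partial_tw\geq\mu'$, we also get $|w'-w|\leq\sup\varrho_U$. If $(y,t)\in H\setminus O$ and $s\leq t$, then $\varrho_U(T(y,s))\leq w(y,t)-w(y,s)$. By \eqref{FlatBounds} and $\mu'\leq\mu/2$,
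\begin{align*}
w^\flat(y,s)+\mu'(t-s)\leq w(y,s)+\big(\tfrac12+\tfrac12\big)\big(w(y,t)-w(y,s)\big)=w(y,t).
\end{align*}
So $w'=w$ outside $O$, and (b) is proved.

Finally, let $F$ be a Lipschitz function on an interval $[0,t_1]$ and $F^*(t):=\max_{s\leq t}F(s)$. Then $0\leq(F^*)'\leq(F')_+$ and $\int(F^*)'\,dt\geq\int F'\,dt$, so that $\|(F^*)'-F'\|_{L^1}\leq2\|(-F')_+\|_{L^1}$. Applying this to $F(t)=w^\flat(y,t)-\mu't$ and integrating in $y$, we find
\begin{align*}
\|\partial_tw'-\partial_tw^\flat\|_{L^1}\leq2\|(\mu'-\partial_tw^\flat)_+\|_{L^1}\leq2\|h'-\partial_tw^\flat\|_{L^1}+2\|(\mu'-h')_+\|_{L^1}.
\end{align*}
This proves (e).
\end{proof}

\appendix
\section{Nearly monotone stretching fields}\label{AppField}
We use the following standard facts on the Monge--Amp\`ere equation \cite[Chapter 1]{Gut}. For every finite measure $\lambda$ on a ball there is a unique convex Alexandrov solution of $\det\nabla^2\psi=\lambda$ with zero boundary values. It obeys the comparison principle, and $\|\psi\|_{L^\infty}^d$ is at most a constant times the total mass of $\lambda$. Monge--Amp\`ere measures converge weakly under uniform convergence.

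\begin{lemma}\label{LemmaConvex}
For every measurable $E\subset B(0,1)$ there is a Lipschitz field $v$ on $B(0,2)$ with symmetric gradient such that $0\leq\nabla v\leq\Id$, $|v|\leq C|E|^{1/d}$, and $\dv v\geq1/2$ a.\,e.\ on $E$.
\end{lemma}
\begin{proof}
By inner regularity and weak-$*$ compactness in $W^{1,\infty}$, we may assume that $E$ is compact and $|E|>0$. Take a continuous $g$ with $\chi_E\leq g\leq1$ and $\int g\,dx\leq2|E|$.

\textit{Step 1.}
The convex functions $\psi$ on $\overline B(0,3)$ with $(|x|^2-9)/2\leq\psi\leq0$ are $3$-Lipschitz and form a compact convex set in the uniform norm. Send $\psi$ to the solution $\tilde\psi$ of $\det\nabla^2\tilde\psi=g(x+\nabla\psi(x))$ with zero boundary values. By comparison this maps the set into itself. The map is continuous, since the gradients of uniformly convergent convex functions converge a.\,e. By Schauder's theorem it has a fixed point $\psi$.

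Extend $\psi$ by $+\infty$, and put $\pi:=(\id+\partial\psi)^{-1}$ and $v:=\id-\pi$. Both are $1$-Lipschitz gradients of convex functions. As $\pi$ does not increase measure, $\int g(x+\nabla\psi)\,dx\leq\int g\,dx$. So $\|\psi\|_{L^\infty}\leq C|E|^{1/d}$, and the same bound holds for $\xi\in\partial\psi(z)$ with $z\in B(0,2)$. Since $v(z)\in\partial\psi(\pi(z))$, monotonicity gives $\langle\xi-v(z),v(z)\rangle\geq0$. Hence $|v(z)|\leq|\xi|\leq C|E|^{1/d}$.

\textit{Step 2.}
Let $F\subset E$ be a compact set on which $v$ is differentiable and $\dv v<1/2$. On $F$ all eigenvalues of $\nabla v$ lie in $[0,1/2)$, so $\det\nabla v<\det\nabla\pi$. For $z\in F$, the fiber $\pi(z)+\partial\psi(\pi(z))$ of $\pi$ is convex and contains $z$ as an isolated point. So it equals $\{z\}$. Thus $\pi$ is injective on $F$, the point $x=\pi(z)$ lies in the open ball, $\partial\psi(x)=\{v(z)\}$, and $g(x+\nabla\psi(x))=1$. By the equation for $\psi$,
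\begin{align*}
\int_F\det\nabla\pi\,dx=|\pi(F)|=|\partial\psi(\pi(F))|=|v(F)|\leq\int_F\det\nabla v\,dx.
\end{align*}
Therefore $|F|=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemmaField}]
Let $U:=\{\mathcal M\chi_M>\eps^{2d}\}$. It contains almost all of $M$, and $|U|\leq C\eps^{-2d}|M|$. In particular $\varrho_U\leq1$.

\textit{Step 1 (near the boundary).}
Let $\mathbf n$ be a bounded Lipschitz field on $\R^d$ which agrees with $\nabla\varrho_\Omega$ in $\Omega$ near $\partial\Omega$, and put $v_0:=\min\{\varrho_\Omega,\eps\varrho_U\}\,\mathbf n$. On $\{0<\varrho_\Omega<\eps\varrho_U\}$ we have $|\nabla v_0-\mathbf n\otimes\mathbf n|\leq C\eps$ and $|\mathbf n|=1$. Almost everywhere else $|\nabla v_0|\leq C\eps$.

\textit{Step 2 (away from the boundary).}
By Vitali's lemma, the set $\{x\in U:\varrho_\Omega\geq\eps\varrho_U\}$ is covered by balls $B(x_i,r_i)$ centered in it, with $r_i=\eps\varrho_U(x_i)/2$, whose doubles have bounded overlap. The doubles lie in $\Omega\cap U$. Since $B(x_i,2\varrho_U(x_i))$ leaves $U$, we have $|M\cap B(x_i,r_i)|\leq C\eps^dr_i^d$. Lemma~\ref{LemmaConvex}, rescaled, gives fields $v_i$ for these sets with $|v_i|\leq C\eps r_i$. Let $\zeta_i$ be standard cutoffs between $B(x_i,r_i)$ and $B(x_i,2r_i)$. Then $|\nabla(\zeta_iv_i)-\zeta_i\nabla v_i|\leq C\eps$.

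The field $v:=v_0+\sum_i\zeta_iv_i$ vanishes outside $\Omega\cap U$. It satisfies $|\nabla v|\leq C$, $\frac12(\nabla v+\nabla v^T)\geq-C\eps\Id$, and $\dv v\geq\frac12-C\eps$ a.\,e.\ on $M$. It remains to replace $\eps$ by $\eps/C$.
\end{proof}

\section{Densities which are uniformly close to one}\label{AppFlow}
On a bounded Lipschitz domain, the Bogovskii operator $\mathcal B$ maps functions in $C_c^\infty(\Omega)$ of mean zero to $C_c^\infty(\Omega;\R^d)$ and is a right inverse of the divergence. Its gradient is built from finitely many Calder\'on--Zygmund operators \cite{CM}, \cite[Section III.3]{Galdi}, so that $\|\nabla\mathcal BF\|_{L^r}\leq Cr\|F\|_{L^r}$ for $2\leq r<\infty$. Summing the exponential series, we obtain
\begin{align}\label{Bogovskii}
\|\mathcal BF\|_{L^\infty}\leq C\|F\|_{L^\infty},\qquad\int_\Omega\exp\big(c|\nabla\mathcal BF|/\|F\|_{L^\infty}\big)\,dx\leq C.
\end{align}

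\begin{proof}[Proof of Lemma \ref{LemmaFlow}]
\textit{Step 1 (uniform bounds).}
First let $g-1\in C_c^\infty(\Omega)$ have mean zero and satisfy $|g-1|\leq2\eps_0$. Put $g_s:=1+s(g-1)$ and $F_s:=\partial_s\log g_s$ for $0\leq s\leq1$. Fix $\zeta\in C_c^\infty(\Omega)$ with integral one. For $N\geq1$ and $s_k:=k/N$, define diffeomorphisms $\phi_s$ by $\phi_0=\id$ and, on $[s_k,s_{k+1}]$,
\begin{align*}
\partial_s\phi_s=v_k(\phi_s),\qquad v_k:=\mathcal B\big(F_{s_k}\circ\phi_{s_k}^{-1}-c_k\zeta\big),\qquad c_k:=\int_\Omega F_{s_k}\circ\phi_{s_k}^{-1}\,dx.
\end{align*}
Since $|\dv v_k|\leq C\eps_0$, the Jacobian $J_s$ of $\phi_s$ lies in $[1/2,2]$. Both $|\nabla\phi_s|$ and $|(\nabla\phi_s)^{-1}|$ are at most $\exp\big(\sum_k\int_{s_k}^{s_{k+1}}|\nabla v_k(\phi_{s'})|\,ds'\big)$. If $\eps_0q$ is small, Jensen's inequality and \eqref{Bogovskii} give
\begin{align}\label{FlowBound}
\int_\Omega|\nabla\phi_s|^q+|\nabla(\phi_s^{-1})|^q\,dx\leq6\max_k\int_\Omega e^{q|\nabla v_k|}\,dx\leq C,
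\end{align}
with $C$ independent of $g$, $N$ and $s$.

\textit{Step 2 (the Jacobian).}
By \eqref{FlowBound} the inverses are equicontinuous, and $|\phi_s-\phi_{s_k}|\leq C/N$ on $[s_k,s_{k+1}]$. Hence, uniformly as $N\to\infty$,
\begin{align*}
\partial_s\log(J_s/g_s)=F_{s_k}(\phi_{s_k}^{-1}\circ\phi_s)-F_s-c_k\zeta(\phi_s)=o(1)-c_k\zeta(\phi_s).
\end{align*}
Since $\int_\Omega F_sg_s\,dx=0$, we have
\begin{align*}
|c_k|=\Big|\int_\Omega F_{s_k}(J_{s_k}-g_{s_k})\,dx\Big|\leq C\|\log(J_{s_k}/g_{s_k})\|_{L^\infty}.
\end{align*}
By Gronwall's lemma, $J_1\to g$ uniformly as $N\to\infty$.

\textit{Step 3 (conclusion).}
A function $g$ as in the lemma is an $L^1$ limit of functions of the kind just treated. So there are diffeomorphisms, equal to the identity near $\partial\Omega$ and satisfying \eqref{FlowBound}, whose Jacobians tend to $g$ in $L^1$. As $q>d$, a subsequence converges, uniformly together with the inverses and weakly in $W^{1,q}$, to a homeomorphism $\phi$. By weak continuity of the determinant, $\det\nabla\phi=g$.
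\end{proof}

\end{document}
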